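# Nonlinear thermoelasticity and interface motion from non-convex lattice models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the equations of nonlinear thermoelasticity in every dimension $d\ge2$ from Newton's equations for an anharmonic crystal, perturbed by weak random collisions that conserve energy and momentum. The limit holds as long as the macroscopic solution is smooth and thermodynamically stable. We verify these conditions, for a positive time, for frame-indifferent crystals at small fixed strain and temperature. We also prove the Funaki–Spohn hydrodynamic limit for non-convex interface potentials at all temperatures and for all times, including at phase transitions. Neither proof uses uniqueness or mixing of Gibbs states.

## 1. Introduction

Kotecký and Luckhaus [KL] derived static nonlinear elasticity from statistical mechanics: the large deviations of a lattice model are governed by a quasiconvex free energy $W$. Adams, Buchholz, Kotecký and Müller [ABKM] proved smoothness and strict quasiconvexity of $W$ at small strain and low temperature. We show that the same $W$ governs the dynamics.

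**Previous results on Hamiltonian dynamics.** Olla, Varadhan and Yau [OVY] derived the Euler equations for a fluid with weak conservative noise. For solids, Braxmeier-Even and Olla [BO] proved the analogue for a one-dimensional chain, whose Gibbs states are product measures. Isothermal chains are treated, also beyond shocks, in [F, MO]. In higher dimensions, nonlinear elastodynamics has been derived at zero temperature [EM, OT]. To my knowledge there is no previous derivation for an anharmonic crystal at positive temperature in dimension $d\ge2$.

**Previous results on interfaces.** The hydrodynamic limit of the Langevin dynamics is known for uniformly convex potentials [FS, N, AD] and for degenerate convex ones [Dar]. Deuschel, Nishikawa and Vignaud [DNV] treat non-convex potentials under the assumption that each tilt has a unique ergodic Gibbs state, which they verify in a high-temperature regime. Uniqueness fails in the Biskup–Kotecký model [BK], and [DNV] call the hydrodynamic limit in that case a "very challenging open problem". The recent non-perturbative results of [BCS] concern equilibrium fluctuations at zero tilt.

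### 1.1 The equation of state

Fix $d\ge2$, $m\ge1$ and a finite set $A\subset\mathbb Z^d\setminus\{0\}$ containing the unit vectors $e_1,\dots,e_d$. For $y:\mathbb Z^d\to\mathbb R^m$ put $Dy(x)=(y_{x+a}-y_x)_{a\in A}$. The entries $a=e_i$ form the matrix $\nabla y(x)$. We identify a matrix $F$ with the map $x\mapsto Fx$ and with $(Fa)_{a\in A}$.

The Hamiltonian is $H=\sum_xU(Dy(x))$, and $\partial_x$ means $\partial/\partial y_x$. Throughout, $U\in C^2$ and, for some $p\ge2$,
$$U(\xi)\ge c|\xi|^p-C,\qquad |U''(\xi)|\le C(1+|\xi|)^{p-2}.\tag{1.1}$$
No convexity is assumed. The microscopic stress is $\sigma(\xi)=\sum_{a\in A}\partial_{\xi_a}U(\xi)\otimes a$.

Let $Q_L=\{1,\dots,L\}^d$, let $Q_L^+$ be the set of $x$ for which $Dy(x)$ involves a site of $Q_L$, and let $H_L=\sum_{x\in Q_L^+}U(Dy(x))$. For a temperature $\theta>0$ define
$$Z_L(y,\theta)=\int e^{-H_L(y+\phi)/\theta}\,d\phi,\qquad f_L=-\theta L^{-d}\log Z_L,\qquad W(F,\theta)=\lim_{L\to\infty}f_L(F,\theta),$$
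where $\phi$ ranges over fields supported in $Q_L$. This is the free energy of [KL]. Periodic boundary conditions give the same function (Corollary 9).

A *Gibbs state* is a shift-invariant law $\mu$ of $y$ modulo constants, with $\mu|Dy(0)|^p<\infty$, whose conditional density in each cube is proportional to $e^{-H/\theta}$. Its *tilt* is $\mu(\nabla y)$. Observables written without a site are evaluated at the origin.

**Theorem 1.** *The function $W(\cdot,\theta)$ is $C^{1,1}_{\rm loc}$. Every ergodic Gibbs state $\mu$ with tilt $F$ and temperature $\theta$ satisfies*
$$\mu(\sigma)=W_F(F,\theta),\qquad \mu\big[(Dy-F)\cdot U'(Dy)\big]=m\theta,\qquad \mu(U)\le C(1+\theta+|F|^p),$$
*with $C$ independent of $F$ and $\theta$. If $W(F,\cdot)$ is differentiable at $\theta$, then $\mu(U)=W-\theta W_\theta$.*

In particular, coexisting phases with the same strain have the same stress.

### 1.2 Thermoelasticity

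Fix a matrix $F_0$. Let $y_x-F_0x$ and the velocities $v_x\in\mathbb R^m$ be $N$-periodic, and write $\operatorname{av}_x$ for the average over a period. The energy at $x$ is $\mathcal E_x=\frac12|v_x|^2+U(Dy(x))$. In macroscopic time, Newton's equations read
$$\dot y_x=Nv_x,\qquad \dot v_x=-N\partial_xH.$$
In addition, each nearest-neighbour pair $\{x,x'\}$ collides at rate $\kappa_N$, where
$$\kappa_N\to\infty,\qquad \kappa_N/N^2\to0.$$
A collision preserves the positions and $v_x+v_{x'}$. We consider two rules.

- **(E) Energy-conserving.** The direction of $v_x-v_{x'}$ is resampled uniformly and its length is kept. In this case we assume $p=2$.
- **(T) Isothermal.** The difference $v_x-v_{x'}$ is resampled from $\mathcal N(0,2\theta_0I)$. Any $p\ge2$ is allowed.

The microscopic collision rate $\kappa_N/N$ may tend to zero. The number of collisions per atom may diverge arbitrarily slowly.

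Define the Helmholtz free energy, stress, entropy and internal energy by
$$\Psi=W-\tfrac m2\theta\log(2\pi\theta),\qquad \Sigma=\Psi_F,\qquad \eta=-\Psi_\theta,\qquad \varepsilon=\Psi+\theta\eta .$$
The macroscopic unknowns are $\bar y(t,r)$ and $\bar\theta(t,r)>0$, with $\bar y-F_0r$ and $\bar\theta$ defined on $\mathbb T^d$. Put $\bar F=\nabla\bar y$, $\bar v=\partial_t\bar y$, $\bar\beta=1/\bar\theta$, $\bar\Sigma=\Sigma(\bar F,\bar\theta)$, and so on. In case (E) the equations are
$$\partial_t\bar v=\operatorname{div}\bar\Sigma,\qquad \partial_t\big(\tfrac12|\bar v|^2+\bar\varepsilon\big)=\operatorname{div}(\bar\Sigma^T\bar v).\tag{1.2}$$
For classical solutions the second equation amounts to $\partial_t\bar\eta=0$. In case (T) it is replaced by $\bar\theta\equiv\theta_0$.

Call a compact set $\mathcal K$ of pairs $(F,\theta)$ *stable* if $W$ is $C^3$ near $\mathcal K$ and, for some $c>0$,
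$$\int\big[W(F+\nabla\varphi,\theta)-W(F,\theta)\big]\,dr\ge c\int|\nabla\varphi|^2\,dr\tag{1.3}$$
for all $(F,\theta)\in\mathcal K$ and $\varphi\in C_c^\infty(\mathbb R^d;\mathbb R^m)$. With $c=0$ this is quasiconvexity, which always holds.

In lattice sums, barred functions are evaluated at $(t,x/N)$. Let $N^dS_N(t)$ be the differential entropy of $(y\text{ modulo constants},v)$ at time $t$. Set
$$z_x=\frac{y_x}{N}-\bar y,\qquad \Delta_N=\mathbb E\operatorname{av}_x|z_x|^2,\qquad \mathcal F_N=\mathbb E\operatorname{av}_x\bar\beta\big[\tfrac12|v_x-\bar v|^2+U(Dy(x))\big]-S_N .$$
We assume that the initial laws have finite mean energy and are in local equilibrium, in the sense that
$$\Delta_N(0)\to0,\qquad \limsup_N\mathcal F_N(0)\le\int\bar\beta\bar\Psi(0,r)\,dr.\tag{1.4}$$
Section 2.2 shows that (1.4) holds, for any smooth profiles, for the local Gibbs law with density proportional to
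$$\exp\Big\{-\sum_x\Big(\bar\beta\big[\tfrac12|v_x-\bar v|^2+U(Dy(x))\big]+N|z_x|^2\Big)\Big\}.\tag{1.5}$$
Write $\xi^L_x$ for the average of a field $\xi$ over $x+Q_L$.

**Theorem 2.** *In case (E) or (T), let $(\bar y,\bar\theta)$ be a $C^3$ solution on $[0,T]$ such that $(\bar F,\bar\theta)$ takes values in a stable set. Assume (1.4). Then $\sup_{t\le T}\Delta_N(t)\to0$. Moreover, put*
$$\xi_x=\big(\nabla y(x),\,v_x,\,\mathcal E_x,\,\sigma(Dy(x))\big),\qquad \bar\xi=\big(\bar F,\,\bar v,\,\tfrac12|\bar v|^2+\bar\varepsilon,\,\bar\Sigma\big).$$
*Whenever $L_N\to\infty$ and $L_N/N\to0$,*
$$\int_0^T\mathbb E\operatorname{av}_x\big|\xi_x^{L_N}(t)-\bar\xi(t,x/N)\big|\,dt\to0 .\tag{1.6}$$
*At every fixed $t$, the momentum field tested against a smooth function converges in $L^1(\mathbb P)$ to its macroscopic value. In case (E), so does the energy field.*

The next theorem verifies the hypotheses for crystals.

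**Theorem 3.** *Let $m=d$ and $A=\{0,\dots,R\}^d\setminus\{0\}$. Suppose that $U$ satisfies (1.1), is smooth with derivatives of polynomial growth, and*
$$U(I)=0,\qquad U(\xi)\ge c\operatorname{dist}^2(\xi,SO(d)).$$
*There is $\delta>0$ such that $W$ is smooth on $\mathcal O=\{|F-I|<\delta,\ 0<\theta<\delta\}$ and every compact subset of $\mathcal O$ is stable. For all smooth initial profiles with $(\bar F,\bar\theta)$ in $\mathcal O$, the solution required in Theorem 2 exists for some $T>0$.*

Here is a frame-indifferent example with $p=2$, in any dimension:
$$U=\sum_{a,b\in\{0,1\}^d}\Big(\sqrt{1+|y_a-y_b|^2}-\sqrt{1+|a-b|^2}\Big)^2+\frac{(\det\nabla y-1)^2}{(1+|\nabla y|^2)^d}.$$
It grows quadratically and vanishes exactly on $SO(d)$. Its Hessian there is transversally nondegenerate, because the complete graph on the vertices of a cube is infinitesimally rigid. So it satisfies the required lower bound.

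### 1.3 Interfaces

Let $m=1$ and $F_0=0$. Let $O$ be either $\mathbb T^d$ or a Lipschitz domain in $\mathbb T^d$, and let $h_b\in C^\infty(\mathbb T^d)$. Sites with $x/N\notin O$ are frozen at $Nh_b(x/N)$. The other sites follow
$$dy_x=-N^2\partial_xH\,dt+N\sqrt{2\theta}\,dB_x,$$
with independent Brownian motions $B_x$. Let $h^N(t,r)=y_{\lfloor Nr\rfloor}(t)/N$.

**Theorem 4.** *Assume (1.1) and $\xi\cdot U'(\xi)\ge c|\xi|^p-C$. Let $\theta>0$, and suppose that $\mathbb E\|h^N(0)-h_0\|_{L^2}^2\to0$ for some $h_0\in L^2$. Then $\mathbb E\|h^N(t)-h(t)\|_{L^2}^2\to0$ for every $t>0$, where $h$ is the unique weak solution of*
$$\partial_th=\operatorname{div}W_F(\nabla h,\theta)\ \text{ in }O,\qquad h=h_b\ \text{ off }O,\qquad h(0)=h_0 .$$

This covers the potentials of [DNV] at every temperature, the double well $\sum_i(\xi_i^2-1)^2$, and the Biskup–Kotecký potential at its transition. It solves the problem quoted above.

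### 1.4 Method and scope

Theorem 1 replaces uniqueness of Gibbs states. Its proof is related to Sheffield's variational principle [S].

For Theorem 2 we follow the relative entropy strategy [Daf, Y, OVY], but we compare the law of the system directly with $W$ instead of with a reference measure. Since $W$ is not convex, coercivity has to come from the gradient structure. This requires a Gårding inequality, an idea taken from the PDE theory of [KS, GKV]. The identification of local states follows [FFL, GPV]. Theorem 4 uses the $L^2$ method of [FS]. The renormalisation theorem of [ABKM] is used only for Theorem 3.

Like [OVY, BO], Theorem 2 needs some noise and stops at shocks. Assumption (1.1) excludes singular potentials.

## 2. Equilibrium

Except in Section 5, we add a constant to $U$ so that $U\ge c|\xi|^p$. We write $\operatorname{Ent}$ for differential entropy. We often use Gibbs' inequality: $\operatorname{Ent}(X)\le-\mathbb E\log\varrho(X)$ for every probability density $\varrho$.

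### 2.1 Finite-volume estimates

Put $n=L^d$ and $\|y\|^p=n^{-1}\sum_{x\in Q_L^+}|Dy(x)|^p$. Let $\gamma_y$ be the Gibbs law in $Q_L$ with boundary condition $y$. We have
$$(c\theta^{m/p})^n\,e^{-Cn(1+\theta+\|y\|^p)/\theta}\le Z_L(y,\theta)\le(C\theta^{m/p})^n .\tag{2.1}$$
For the lower bound, restrict to $|\phi_x|\le\theta^{1/p}$. For the upper bound, keep only the increments in direction $e_1$ and use them as coordinates.

Jensen's inequality gives $\gamma_y(H_L)\le2\theta\log[Z_L(y,2\theta)/Z_L(y,\theta)]$. Hence
$$n^{-1}\gamma_y(H_L)\le C(1+\theta+\|y\|^p),\tag{2.2}$$
with $C$ independent of $\theta$.

In the next estimates, constants are locally uniform in $\theta$. Convexity of $|\cdot|^p$ gives $H_L(F+\phi)\ge cn|F|^p$. Together with (2.1), this yields
$$|f_L(y,\theta)|\le C(1+\|y\|^p),\qquad f_L(F,\theta)\ge c|F|^p-C.\tag{2.3}$$
For any field $h$, Jensen's inequality also gives
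$$\frac{f_L(y+h,\theta')}{\theta'}-\frac{f_L(y,\theta)}{\theta}\le\frac1n\,\gamma_y\Big[\frac{H_L(\cdot+h)}{\theta'}-\frac{H_L}{\theta}\Big].\tag{2.4}$$
Take $\theta'=\theta$, apply Hölder's inequality and (2.2), and then exchange $y$ and $y+h$:
$$|f_L(y+h,\theta)-f_L(y,\theta)|\le C(1+\|y\|+\|h\|)^{p-1}\|h\|.\tag{2.5}$$

### 2.2 Tiling

Let $A\subset[-R,R]^d$. In a cube or torus of side $N$, take a maximal regular array of disjoint cubes of side $L+2R$. Their concentric subcubes of side $L$ are the *blocks*, and the remaining sites form the *corridor*. No term of $H$ involves two blocks. The corridor has density $O(1/L+L/N)$, and it is connected because $d\ge2$.

Given a $C^1$ profile $\bar y$ and a continuous $\bar\theta>0$, define a trial law as follows. On the corridor, the variables $y_x-N\bar y(x/N)$ are independent and uniform on $[0,1]^m$. Given these, the blocks are independent, and the block $x+Q_L$ has its Gibbs law at temperature $\bar\theta(x/N)$.

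The boundary condition of this block is an affine map with matrix $\nabla\bar y(x/N)$, plus a field $h$ with $\|h\|\le CL^{-1/p}+o_N(1)$. The corridor variables have entropy zero, and the terms of $H$ that involve no block are bounded. By (2.2) and (2.5),
$$\limsup_N N^{-d}\Big\{\mathbb E\sum_x\bar\beta\,U(Dy(x))-\operatorname{Ent}(y)\Big\}\le\int\bar\beta f_L(\nabla\bar y,\bar\theta)\,dr+CL^{-1/p}.\tag{2.6}$$
Poincaré's inequality in each block gives $\mathbb E\operatorname{av}_x|z_x|^2\le CL^2/N^2$.

**Lemma 5.** *The limit $W$ exists. It is concave in $\theta$, and quasiconvex and $C^{1,1}_{\rm loc}$ in $F$. It inherits the bounds (2.3) and (2.5). Locally in $\theta$, it is Lipschitz in $\theta$ with constant $C(1+|F|^p)$.*

*Proof.* Apply (2.6) in a cube with $\bar y=Fr+\varphi$, where $\varphi\in C_c^\infty((0,1)^d)$. By Gibbs' inequality,
$$\limsup_Nf_N(F,\theta)\le\int_{(0,1)^d} f_L(F+\nabla\varphi,\theta)\,dr+CL^{-1/p}.$$
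The choice $\varphi=0$ proves that the limit exists, and general $\varphi$ proves quasiconvexity. (These two facts are due to [KL].) Each $f_L$ is an infimum of affine functions of $\theta$. Concavity and (2.3) give the Lipschitz bound in $\theta$.

For regularity we argue as in [BKK]. Take $h=G$ linear in (2.4) and use Taylor's formula and (2.2). For some matrix $P$ we obtain
$$\rho(G):=W(F+G,\theta)-W(F,\theta)-P:G\le C|G|^2\qquad(|G|\le1),$$
with $C$ locally uniform in $F$. Quasiconvexity implies convexity in each matrix entry. So the average of $\rho$ over the $2^{md}$ sign changes of the entries of $G$ is at least $\rho(0)=0$. Hence $|\rho(G)|\le C'|G|^2$, which proves $C^{1,1}_{\rm loc}$ regularity. ∎

On the torus we need two more consequences of Gibbs' inequality:
$$S_N\le\delta\,\mathbb E\operatorname{av}_x\mathcal E_x+C_\delta\quad(\delta>0),\qquad \operatorname{Ent}(y,v)\le N^dS_N+m\log N+C+\Delta_N .\tag{2.7}$$
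For the first, use the increments along a spanning tree as coordinates. For the second, compare $y_x$ with a Gaussian at a site that minimises $\mathbb E|z_x|^2$.

We can now check that (1.5) satisfies (1.4). That law minimises the mean of the sum in its exponent minus the entropy. Compare it with the trial law, completed by independent Maxwellian velocities with mean $\bar v$ and temperature $\bar\theta$. By (2.6) and (2.7), letting $L\to\infty$ after $N$,
$$\limsup_N\big[\mathcal F_N(0)+(N-1)\Delta_N(0)\big]\le\int\bar\beta\bar\Psi\,dr .$$
Since $\mathcal F_N\ge-C$ by (2.7), both parts of (1.4) follow.

### 2.3 Proof of Theorem 1

Let $\mathcal I$ be the shift-invariant $\sigma$-field.

**Lemma 6.** *Let $\mu$ be any shift-invariant law with $\mu|Dy|^p<\infty$. Put $F=\mu(\nabla y\mid\mathcal I)$ and $\psi_x=y_x-y_0-Fx$. Then*
$$\max_{|x|\le L}\|\psi_x\|_{L^p(\mu)}=o(L),\qquad f_L(y,\theta)\to W(F,\theta)\ \text{ in }L^1(\mu).$$

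*Proof.* By the ergodic theorem, $(y_{ke_i}-y_0)/k$ converges in $L^p$. A unit shift changes it by $O(1/k)$ in $L^p$. The limit is therefore $\mathcal I$-measurable and equals $Fe_i$. Summing along coordinate paths proves the first claim.

Let $\zeta$ be a cutoff supported in $Q_L$, equal to $1$ outside a boundary layer of width $\delta L$, with $|\nabla\zeta|\le C/(\delta L)$. Put $h=(1-\zeta)\psi$. Outside $Q_L$, the field $y$ equals $F+h$ up to a constant. Also,
$$\mu\|h\|^p\le C\delta+C(\delta L)^{-p}\max_{|x|\le CL}\mu|\psi_x|^p .$$
This tends to zero if $\delta=\delta_L\to0$ slowly. Now use (2.5), Hölder's inequality and dominated convergence. ∎

Let $\mu$ be an ergodic Gibbs state. Integrate (2.4), with $h=G$ linear, against $\mu$. On the right use the Gibbs property. On the left apply Lemma 6 to $y$ and to $y+G$. This gives
$$\frac{W(F+G,\theta')}{\theta'}-\frac{W(F,\theta)}{\theta}\le\frac{\mu[U(Dy+G)]}{\theta'}-\frac{\mu[U(Dy)]}{\theta}.$$
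Equality holds at $(G,\theta')=(0,\theta)$, so the partial derivatives of the two sides agree there whenever they exist. This proves the formulas for $\mu(\sigma)$ and $\mu(U)$. The bound on $\mu(U)$ follows from (2.2), applied to the boundary condition $F+h$ from the proof of Lemma 6.

Finally, take $\zeta_x=\zeta(x/L)$, where $\zeta\in C_c^\infty((0,1)^d)$ has integral one. Integration by parts in $Q_L$ gives $\mu(\psi_x\cdot\partial_xH)=m\theta$ for $x\in Q_L$. Therefore
$$m\theta\sum_x\zeta_x=\sum_x\mu\big[D(\zeta\psi)(x)\cdot U'(Dy(x))\big]=\mu\big[(Dy-F)\cdot U'(Dy)\big]\sum_x\zeta_x+o(L^d).$$
The last step uses $|\nabla\zeta_x|\le C/L$, Hölder's inequality and Lemma 6. Dividing by $L^d$ finishes the proof. ∎

### 2.4 Recognising Gibbs states

Let $\mathcal C$ be the class of bounded $C^1$ functions, with bounded derivatives, of finitely many increments and velocities. A shift-invariant law with $\mu|Dy|^p<\infty$ is a Gibbs state at temperature $\theta>0$ as soon as
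$$\mu(\chi\,\partial_xH)=\theta\,\mu(\partial_x\chi)\qquad\text{for all $x$ and all }\chi=\chi(y)\in\mathcal C.\tag{2.8}$$
To see this, take $\chi=e^{H_L/\theta}\tilde\chi$, with $\tilde\chi$ compactly supported in all the increments involved. It follows that $e^{H_L/\theta}$ times the conditional law in $Q_L$ has zero distributional gradient.

To pass identities to ergodic components, we use the finite products
$$\Pi_L=\prod_ig_i^L\ \longrightarrow\ \Pi=\prod_i\mu(g_i\mid\mathcal I),\qquad g_i\in\mathcal C,\tag{2.9}$$
where $g^L$ is the average of the translates of $g$ over $Q_L$. The limits $\Pi$ form a multiplicative class that generates $\mathcal I$ modulo null sets.

## 3. Local limits and coercivity

Consider any random periodic configurations $\omega^N(t)=(y,v)$, $t\in[0,T]$, with $\mathbb E\operatorname{av}_x\mathcal E_x+|S_N|\le C$. For a continuous function $g(t,r,\omega)$ depending on finitely many increments and velocities, put
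$$\langle g\rangle_N(t)=\mathbb E\operatorname{av}_xg\big(t,x/N,\tau_x\omega^N(t)\big),$$
where $\tau_x$ moves the site $x$ to the origin.

With $t$ and $x$ uniform, the laws of $(t,x/N,\tau_x\omega^N(t))$ are tight. Take a subsequential limit and disintegrate it over $(t,r)$. This gives laws $\mu_{t,r}$, which for almost every $(t,r)$ are shift-invariant and have finite mean energy. Put $\langle g\rangle(t)=\int\mu_{t,r}(g)\,dr$.

Limits of functions of $t$ are taken weak-$*$ in $L^\infty(0,T)$, along further subsequences. The resulting inequalities hold for almost every $t$.

If $|g|$ is bounded by a power less than one of a local energy, plus a constant, then $\lim_N\langle g\rangle_N=\langle g\rangle$ by uniform integrability. The energy itself may concentrate. By Fatou's lemma its defect is nonnegative:
$$k(t):=\lim_N\langle\mathcal E_0\rangle_N-\langle\mathcal E_0\rangle\ge0 .$$
Suppose that $|g|\le K(1+\hat{\mathcal E})$, where $\hat{\mathcal E}$ is a convex combination of finitely many $\mathcal E_x$. Fatou's lemma for $K(1+\hat{\mathcal E})\pm g$ gives
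$$\big|\lim_N\langle g\rangle_N-\langle g\rangle\big|\le Kk.\tag{3.1}$$

Under $\mu=\mu_{t,r}$, define the random local strain, velocity and temperature by
$$F=\mu(\nabla y\mid\mathcal I),\qquad u=\mu(v_0\mid\mathcal I),\qquad \theta=m^{-1}\mu(|v_0-u|^2\mid\mathcal I).$$
Let $\Lambda(s)=s-1-\log s$, with $\Lambda(0)=\infty$.

**Lemma 7.** *For continuous $\bar v$ and $\bar\theta>0$,*
$$\lim_N\mathcal F_N\ge\Big\langle\bar\beta\big[\tfrac12|u-\bar v|^2+\Psi(F,\bar\theta)\big]+\tfrac m2\Lambda(\theta/\bar\theta)\Big\rangle+(\min\bar\beta)\,k .$$
*In particular, $\theta>0$ almost surely.*

*Proof.* Fix $L$, $M\ge1$ and $\delta>0$, and put $n=L^d$. Define $H_L^M$ and $f_L^M$ using the potential $U^M=\min\{U,M(1+|\xi|)\}$.

For the velocities in a block, let $\hat v$ be their average and $\hat\theta=(mn)^{-1}\sum|v_x-\hat v|^2$. Consider the probability density
$$\varrho(v)=Y^{-1}e^{-|\hat v|}(\hat\theta+\delta)^{-mn/2}.$$
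Polar coordinates give $Y=C_m(n/\delta)^{m/2}(\pi mn)^{m(n-1)/2}/\Gamma(mn/2)$. By Stirling's formula, $n^{-1}\log Y\to\frac m2(1+\log2\pi)$.

We build a comparison density on the torus as follows.

- The corridor velocities, and the increments along a spanning tree of the corridor, are independent with density proportional to $e^{-|\cdot|}$.
- Given these, the blocks are independent. In $x+Q_L$, the positions have the Gibbs law of $U^M$ at temperature $\bar\theta(t,x/N)$, and the velocities have density $\varrho$.

Apply Gibbs' inequality and average over all translates of the array of blocks. If $\rho_{L,N}$ is the density of the blocks, then
$$S_N\le\rho_{L,N}\Big\langle\bar\beta\big[n^{-1}H_L^M-f_L^M(y,\bar\theta)\big]-n^{-1}\log\varrho\Big\rangle_N+C\Big(\frac1L+\frac LN\Big).$$
The observable is continuous and grows at most linearly, so we may let $N\to\infty$. Then let $M\to\infty$ by monotone convergence, $L\to\infty$ by Lemma 6 and the ergodic theorem, and finally $\delta\to0$. The bound (2.3) provides domination in $(t,r)$. We obtain
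$$\lim_NS_N\le\big\langle\bar\beta[U-W(F,\bar\theta)]+\tfrac m2(1+\log2\pi\theta)\big\rangle .$$
Fatou's lemma for $(\bar\beta-\min\bar\beta)\mathcal E_0$ gives
$$\lim_N\big\langle\bar\beta[\tfrac12|v_0-\bar v|^2+U]\big\rangle_N\ge\big\langle\bar\beta[\tfrac12|u-\bar v|^2+\tfrac m2\theta+U]\big\rangle+(\min\bar\beta)\,k .$$
Subtracting the two inequalities proves the lemma. ∎

The next lemma shows that the local strain $F$ inherits integral inequalities valid for gradients.

**Lemma 8.** *Let $\bar y$ be $C^1$, with $\bar y-F_0r$ periodic. Let $\Gamma(t,r,G)$ be continuous with $|\Gamma|\le C(1+|G|^p)$, and let $K\ge0$. Suppose that*
$$\int_{\mathbb T^d}\big[\Gamma(t,r,\nabla\varphi)+K|\varphi|^2\big]dr\ge0$$
*for all $t$ and all periodic Lipschitz $\varphi$. If $K>0$, assume also that $\Delta_N$ is uniformly bounded. Then*
$$\langle\Gamma(t,r,F-\bar F)\rangle+K\lim_N\Delta_N\ge0,$$
*where the last term is omitted if $K=0$.*

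*Proof.* Let $t$ be random with a continuous density $\alpha$, let $r$ be uniform, and let $\mathbf E$ include these averages. Let $\varphi$ be the multilinear interpolation of $x/N\mapsto z_x^L(t)$, minus its mean. Jensen's and Poincaré's inequalities give
$$\mathbf E|\varphi|^2\le\int\alpha\Delta_N\,dt,\qquad \mathbf E(|\varphi|+|\nabla\varphi|)^p\le C.$$
Up to $o_N(1)$, each column of $\nabla\varphi+\bar F$ is a convex combination of the corresponding columns of $(\nabla y)^L$ at the corners of the cell containing $r$. By the ergodic theorem, $(t,r,\nabla\varphi)$ converges in law to $(t,r,F-\bar F)$ if $L=L(N)\to\infty$ slowly enough.

Let $M$ be the Hardy–Littlewood maximal function of $|\varphi|+|\nabla\varphi|$. Then $\mathbf EM^p\le C$. Along a subsequence, $M$ converges in law, jointly with the previous variables, to some $M_\infty\in L^p$.

For $\lambda\ge1$, Lipschitz truncation [AF] gives a periodic $\varphi_\lambda$ with $\|\varphi_\lambda\|_{W^{1,\infty}}\le C\lambda$. It agrees with $\varphi$, together with its gradient, almost everywhere on $\{M\le\lambda\}$. The hypothesis applied to $\varphi_\lambda$ yields
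$$0\le\mathbf E\big[\Gamma(t,r,\nabla\varphi)\mathbf 1_{M\le\lambda}\big]+K\,\mathbf E|\varphi|^2+C\lambda^p\,\mathbf P(M>\lambda).$$
Let $N\to\infty$, with $\lambda$ not an atom of $M_\infty$. Then let $\lambda\to\infty$, using $\lambda^p\mathbf P(M_\infty>\lambda)\to0$. Since $\alpha$ is arbitrary, the claim follows. ∎

**Corollary 9.** *Let $Z_N^{\rm per}$ be the integral of $e^{-H/\theta}$ over fields $y$, modulo constants, for which $y-F_0$ is $N$-periodic. Then $-\theta N^{-d}\log Z_N^{\rm per}\to W(F_0,\theta)$.*

*Proof.* The upper bound follows from (2.6) and (2.7). For the lower bound, take the periodic Gibbs law with Maxwellian velocities. Its energy and entropy per site are bounded, by the upper bound and (2.7). By Lemma 7, any subsequential limit is at least $\langle W(F,\theta)\rangle$, where $\theta$ is the given temperature. Quasiconvexity also holds for periodic test functions. So Lemma 8, with $K=0$ and $\Gamma=W(F_0+G,\theta)-W(F_0,\theta)$, finishes the proof. ∎

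Now let $(\bar y,\bar\theta)$ be as in Theorem 2, and put
$$\mathcal W(t,r,G)=\bar\beta\big[W(\bar F+G,\bar\theta)-W(\bar F,\bar\theta)-\bar\Sigma:G\big],\qquad V(G)=|G|^2+|G|^p .$$

**Lemma 10 (Gårding inequality).** *There are $c,K>0$ such that, for all $t$ and all periodic Lipschitz $\varphi$,*
$$\int\mathcal W(t,r,\nabla\varphi)+K\int|\varphi|^2\ge c\int V(\nabla\varphi).$$

*Proof.* We suppress $t$. Using $C^3$ regularity for small $G$ and Lemma 5 for all other $G$, we have
$$|\mathcal W|\le CV,\qquad |\mathcal W(r,G)-\mathcal W(r',G)|\le C|r-r'|V(G),\qquad \mathcal W\ge cV-C\min\{1,|G|^2\}.\tag{3.2}$$
A convex combination of (1.3) and the last bound gives
$$\int\mathcal W(r_0,\nabla\phi)\ge c_1\int V(\nabla\phi)$$
for every fixed $r_0$ and every compactly supported Lipschitz $\phi$.

We may assume that $\varphi$ has mean zero. Cut the torus into cubes of side $s$ with centres $r_j$. In each cube take a cutoff $\zeta_j$ that equals $1$ outside a boundary layer of relative volume $\delta$. Let $B$ be the union of the layers. Apply the last inequality to $\zeta_j\varphi$ at $r_j$, sum over $j$, and use (3.2):
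$$\int\mathcal W(r,\nabla\varphi)\ge(c_1-Cs)\int V(\nabla\varphi)-C\int_BV(\nabla\varphi)-C_{s,\delta}\int V(\varphi).$$
Averaging over translates of the partition replaces $\int_B$ by $\delta\int$. For small $s$ and $\delta$ we obtain
$$\int\mathcal W(r,\nabla\varphi)\ge\frac{c_1}2\int V(\nabla\varphi)-C\|\varphi\|_2^2-C\|\varphi\|_p^p .$$

It remains to remove the last term. If $\int V(\nabla\varphi)$ exceeds a large constant, the lemma follows directly from the last bound in (3.2). Otherwise $\|\varphi\|_2\le C$ by Poincaré's inequality. Compactness of the embedding $W^{1,p}\subset L^p$ then gives, for every $\delta>0$,
$$\|\varphi\|_p^p\le\delta\|\nabla\varphi\|_p^p+C_\delta\|\varphi\|_2^p\le\delta\|\nabla\varphi\|_p^p+C'_\delta\|\varphi\|_2^2 .$$
Taking $\delta$ small completes the proof. ∎

## 4. Proof of Theorem 2

### Step 1. Entropy production

Let $\pi$ be the periodic law proportional to $\exp(-\sum_x\mathcal E_x/\theta_0)$, with $y$ taken modulo constants. In case (E), set $\theta_0=1$. The Hamiltonian flow is global, because it conserves energy, and it preserves $\pi$. The collision operator $P_b$ of a bond $b$ is a conditional expectation under $\pi$.

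Let $\rho_t$ be the density of the process with respect to $\pi$, and put $\mathcal H(\rho)=\int\rho\log\rho\,d\pi$. Then
$$\mathcal H(\rho_t)=N^d\big(\langle\mathcal E_0\rangle_N/\theta_0-S_N\big)+\text{const}$$
is nonincreasing. In case (E) the energy is conserved, so $S_N$ is nondecreasing. From (1.4) and (2.7) we get
$$\mathcal H(\rho_0)\le CN^d,\qquad \sup_{t\le T}\big(\langle\mathcal E_0\rangle_N+|S_N|\big)\le C .$$
Thus Section 3 applies. Since $\dot z_x=v_x-\bar v$, the functions $\Delta_N^{1/2}$ are uniformly Lipschitz. We may assume that $\Delta_N\to\Delta$ uniformly.

By Pinsker's inequality,
$$I_b(\rho):=\mathcal H(\rho)-\mathcal H(P_b\rho)\ge\tfrac12\|\rho-P_b\rho\|_{L^1(\pi)}^2.$$
Let $\lambda$ be the total collision rate, and let $T_s$ be the action of the flow on densities. Conditioning on the last collision gives
$$\rho_{t+h}=e^{-\lambda h}T_h\rho_t+\kappa_N\sum_b\int_0^he^{-\lambda(h-s)}T_{h-s}P_b\rho_{t+s}\,ds .$$
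The functional $\mathcal H$ is convex, invariant under $T_s$, and nonincreasing along the process. Hence
$$\mathcal H(\rho_{t+h})\le\mathcal H(\rho_t)-\kappa_Ne^{-\lambda h}\int_t^{t+h}\sum_bI_b(\rho_s)\,ds.$$
Sum over a partition of $[0,T]$ and let its mesh tend to zero. By Cauchy–Schwarz,
$$\int_0^TN^{-d}\sum_b\|\rho_t-P_b\rho_t\|_{L^1(\pi)}\,dt\le C\kappa_N^{-1/2}.\tag{4.1}$$

### Step 2. Local equilibrium

Let $\mathcal A=\sum_x(v_x\cdot\partial_x-\partial_xH\cdot\partial_{v_x})$. For almost every $(t,r)$, the law $\mu=\mu_{t,r}$ satisfies
$$\mu(P_bg)=\mu(g),\qquad \mu(\mathcal Ag)=0\qquad(g\in\mathcal C).\tag{4.2}$$
The first identity follows from (4.1). For the second, apply Dynkin's formula to $\langle\alpha g\rangle_N$, where $\alpha(t,r)$ is smooth, and divide by $N$. By (4.1), the collision term is $O(\kappa_N^{1/2}/N)$, which tends to zero.

We now identify the ergodic components $\nu$ of $\mu$. A collision changes the function $\Pi_L$ of (2.9) by $O(L^{-d})$. Testing with $g\Pi_L$ therefore shows that almost every $\nu$ is invariant under every $P_b$.

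A law that is invariant under $P_b$ is invariant under exchange of the two velocities of $b$. So under $\nu$ the velocities are exchangeable given $y$. By de Finetti's theorem and ergodicity, they are i.i.d. and independent of $y$. Since $v_x-v_{x'}$ is isotropic, their covariance matrix is $\theta I$. In case (T), $\theta=\theta_0$.

This independence implies $\nu(\mathcal Ag_i)=0$ whenever $g_i$ depends only on $v$ or only on $y$. In the first case use $\nu(\partial_xH)=0$, which follows from shift invariance. In the second case use $\sum_x\partial_xg_i=0$.

Form $\Pi_L$ from such functions $g_i$. The ergodic theorem gives $\mathcal A\Pi_L\to0$ in $L^1(\mu)$. Testing (4.2) with $g\Pi_L$ yields $\mu(\Pi\,\mathcal Ag)=0$. These special products $\Pi$ still generate $\mathcal I$, because $\nu$ is determined by its position and velocity marginals. Hence $\nu(\mathcal Ag)=0$ for all $g\in\mathcal C$ and almost every $\nu$.

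By truncation we may take $g=(v_x-u)\chi(y)$. The resulting identity is exactly (2.8), and $\theta>0$ by Lemma 7. We have proved:

> Under almost every component $\nu$, the positions form an ergodic Gibbs state with tilt $F$ and temperature $\theta$. The velocities are independent of the positions and have mean $u$ and covariance $\theta I$.

### Step 3. Coercivity of the relative entropy

Define
$$\ell=\bar\beta\big[\tfrac12|v_0-\bar v|^2+U-\bar\Psi-\bar\Sigma:(\nabla y-\bar F)\big],\qquad R_N=\langle\ell\rangle_N-S_N .$$
By (1.4) and summation by parts, $\limsup_NR_N(0)\le0$. Put
$$G=F-\bar F,\qquad w=u-\bar v,\qquad \mathcal D=V(G)+|w|^2+\Lambda(\theta/\bar\theta),\qquad X=\langle\mathcal D\rangle+k .$$
Lemma 7 gives
$$\lim_NR_N\ge\big\langle\tfrac12\bar\beta|w|^2+\mathcal W(t,r,G)+\tfrac m2\Lambda(\theta/\bar\theta)\big\rangle+ck.$$
By Lemma 10, we may apply Lemma 8 to $\Gamma=\mathcal W-cV$. Therefore
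$$cX\le\lim_NR_N+K\Delta .\tag{4.3}$$
In particular, $X$ is bounded.

To control $\Delta$, note that $\mathbb E\operatorname{av}_x|z_x-z_x^L|^2\le CL^2/N^2$. Integrating $\dot z^L$ in time gives
$$\Delta_N(t)\le o(1)+C\int_0^t\langle|v_0^L-\bar v|^2\rangle_N\,ds.$$
Apply (3.1), whose constant here is independent of $L$, and then let $L\to\infty$:
$$\Delta(t)\le C\int_0^tX\,ds.\tag{4.4}$$

### Step 4. Growth of the relative entropy

Let $B$, $\phi$ and $\alpha$ be $C^2$ functions of $r$ with matrix, vector and scalar values respectively. Summation by parts gives
$$\frac d{dt}\langle B:\nabla y\rangle_N=-\langle\operatorname{div}B\cdot v_0\rangle_N+o(1),\qquad \frac d{dt}\langle\phi\cdot v_0\rangle_N=-\langle\nabla\phi:\sigma\rangle_N+o(1).$$
In case (E) it also gives
$$\frac d{dt}\langle\alpha\mathcal E_0\rangle_N=-\langle\nabla\alpha\cdot J\rangle_N+o(1),\qquad J=\sum_{a\in A}\big(\partial_{\xi_a}U(Dy(0))\cdot v_a\big)\,a .$$
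Here $|J|$ is bounded by a constant times one plus a local energy, because $p=2$.

The errors are $O(1/N+\kappa_N/N^2)$. Indeed, a collision replaces $v_x$, in conditional mean, by $(v_x+v_{x'})/2$. In case (E) it averages the kinetic energies in the same way. So the collisions contribute only $\kappa_N$ times a discrete Laplacian of the test function.

In case (E), combine the three identities with the monotonicity of $S_N$. In case (T), $\bar\beta$ is constant; combine the first two with the monotonicity of $\bar\beta\langle\mathcal E_0\rangle_N-S_N$. In both cases,
$$R_N(t)\le o(1)+\int_0^t\langle q\rangle_N\,ds,\tag{4.5}$$
where
$$q=\partial_t\ell-\nabla\bar\beta\cdot J+\nabla(\bar\beta\bar v):\sigma+\operatorname{div}(\bar\beta\bar\Sigma)\cdot v_0-\operatorname{div}(\bar\beta\bar\Sigma^T\bar v).$$
The last term has integral zero and is included for convenience.

Fix a component $\nu$. Write $\Sigma=\nu(\sigma)$ and $\varepsilon=\nu(U)+m\theta/2$. Step 2 gives $\nu(J)=\Sigma^Tu$. Using $\partial_t\bar v=\operatorname{div}\bar\Sigma$ and $\bar\beta\,\partial_t\bar\theta=-\bar\theta\,\partial_t\bar\beta$, we find
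$$\nu(\partial_t\ell)=\partial_t\bar\beta\,\big[\tfrac12|w|^2+\varepsilon-\bar\varepsilon-\bar\Sigma:G\big]-\bar\beta\,w\cdot\operatorname{div}\bar\Sigma-\bar\beta\,\partial_t\bar\Sigma:G .$$
The other four terms of $q$ have total mean
$$-w\cdot(\Sigma-\bar\Sigma)\nabla\bar\beta+\bar\beta\,\partial_t\bar F:(\Sigma-\bar\Sigma)+\bar\beta\,w\cdot\operatorname{div}\bar\Sigma.$$
Hence
$$\nu(q)=\partial_t\bar\beta\,\big[\tfrac12|w|^2+\varepsilon-\bar\varepsilon-\bar\Sigma:G\big]-w\cdot(\Sigma-\bar\Sigma)\nabla\bar\beta+\bar\beta\big[\partial_t\bar F:(\Sigma-\bar\Sigma)-\partial_t\bar\Sigma:G\big].\tag{4.6}$$

We claim that $|\nu(q)|\le C\mathcal D$.

Suppose first that $G$ and $\vartheta=\theta-\bar\theta$ are small. By Theorem 1, $\Sigma$ and $\varepsilon$ are the values at $(F,\theta)$ of the $C^2$ thermodynamic functions of Section 1.2. Since $d\varepsilon=\Sigma:dF+\theta\,d\eta$, the part of (4.6) that is linear in $(G,\vartheta,w)$ equals
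$$\bar\beta\Big[\Psi''\big((\partial_t\bar F,\partial_t\bar\theta),(G,\vartheta)\big)-\partial_t\bar\Sigma:G\Big]=-\bar\beta\,\vartheta\,\partial_t\bar\eta .$$
This vanishes, because $\partial_t\bar\eta=0$ in case (E) and $\vartheta=0$ in case (T). The remainder is $O(|G|^2+\vartheta^2+|w|^2)$, as required.

Otherwise $\mathcal D\ge c(1+\theta+|F|^p+|w|^2)$. The claim then follows from the energy bound in Theorem 1 and from $|\Sigma|\le C(1+\nu(U))^{1-1/p}$. The product of $w$ and $\Sigma$ occurs only in case (E), where $p=2$.

By the claim, (3.1) and (4.5),
$$\lim_NR_N(t)\le C\int_0^tX\,ds .$$
Together with (4.3) and (4.4), this gives $X(t)\le C\int_0^tX\,ds$. Gronwall's lemma yields $X=0$, and then $\Delta=0$.

### Step 5. Conclusion

We have shown that $k=0$ and that $(F,u,\theta)=(\bar F,\bar v,\bar\theta)$ almost surely. By Theorem 1, $\nu(\xi_0)=\bar\xi$ for almost every component. By (3.1) and the ergodic theorem,
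$$\lim_{L\to\infty}\lim_N\int_0^T\langle|\xi_0^L-\bar\xi|\rangle_N\,dt=0.$$
An $L_N$-block average is an average of $L$-block averages, up to a mean error $O(L/L_N)$. This proves (1.6) along the subsequence. Every subsequence has such a further subsequence, so (1.6) and $\sup_t\Delta_N\to0$ hold in full.

Finally, let $Y_N(t)$ be the tested momentum field or, in case (E), the tested energy field. As in Step 4, its drift is bounded by $C(1+\operatorname{av}_x\mathcal E_x)$. A collision changes $Y_N$ by at most $CN^{-d-1}$ times the momentum or energy transferred.

The predictable quadratic variation therefore grows at rate at most $C\kappa_NN^{-2}(1+\operatorname{av}_x\mathcal E_x)^j$, with $j=1$ for momentum and $j=2$ for energy. In the second case the total energy is conserved, and we condition on it. In both cases,
$$\mathbb E|Y_N(t)-Y_N(s)|\le C|t-s|+o(1).$$
Together with (1.6), this gives convergence at every fixed time. ∎

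## 5. Proof of Theorem 3

We use the following form of the abstract smoothness theorem in [ABKM, Chapter 2]. The generalised gradients used there are linear coordinates on $(\mathbb R^m)^A$.

> **Theorem [ABKM].** Let $\mathsf q$ be a positive definite quadratic form on $(\mathbb R^m)^A$, and let $0<\zeta<1$. Let $\mathbf B$ be the Banach space of $C^3$ functions with finite norm
> $$\|K\|=\sup_z e^{-(1-\zeta)\mathsf q(z)/2}\sum_{|\alpha|\le3}|\partial^\alpha K(z)|.$$
> Let $\mathbb E_N$ be the expectation for the mean-zero $N$-periodic Gaussian field with Hamiltonian $\frac12\sum_x\mathsf q(D\phi(x))$. There are an integer $b>1$ and a ball around $0$ in $\mathbf B$ on which the functions
> $$K\mapsto N^{-d}\log\mathbb E_N\prod_x\big(1+K(D\phi(x))\big),\qquad N=b^j,$$
> are smooth, with derivatives of each order bounded uniformly in $j$.

**A quadratic null Lagrangian.** As in [FT, ABKM], we remove the rotational degeneracy by adding a null Lagrangian. We choose a quadratic one, so that $p=2$ is allowed in every dimension:
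$$\mathsf n(G)=(\operatorname{tr}G)^2-\operatorname{tr}(G^2).$$
Let $P\in SO(d)$. The nonzero eigenvalues of $P-I$ come in pairs $\lambda_j,\bar\lambda_j$ with $\operatorname{Re}\lambda_j\le0$. Hence
$$\mathsf n(P-I)\ge\sum_j\big[4(\operatorname{Re}\lambda_j)^2-2\operatorname{Re}(\lambda_j^2)\big]=2\sum_j|\lambda_j|^2=|P-I|^2 .$$

For $z\in(\mathbb R^d)^A$, let $\tilde z$ be the multilinear interpolation of $z$ on $[0,1]^d$, with $z_0=0$. Put $\mathsf N(z)=\int_{[0,1]^d}\mathsf n(\nabla\tilde z)$. This is a quadratic form. If $P$ is a rotation nearest to $I+z$, then
$$\mathsf N(z)\ge\tfrac12|P-I|^2-C\operatorname{dist}^2(I+z,SO(d)).$$
So for a small constant $a_0>0$,
$$\tilde U(z):=U(I+z)+a_0\mathsf N(z)\ge c|z|^2,\qquad \tilde U(0)=0 .$$

For periodic $\phi$ we have $\sum_x\mathsf N(G+D\phi(x))=N^d\mathsf n(G)$. By Corollary 9, the periodic free energy of $\tilde U$ is therefore
$$\tilde W(G,\theta)=W(I+G,\theta)+a_0\mathsf n(G).$$
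Comparison with a Gaussian integral gives, for all $G$ and small $\theta$,
$$\tilde W(G,\theta)\ge c|G|^2-\theta\log(C\theta^{d/2})\ge c|G|^2.\tag{5.1}$$

**Joint smoothness in strain and temperature.** Put $\mathsf q=\tilde U''(0)$ and
$$B(G,s,z)=\int_0^1(1-\tau)\,\tilde U''(G+\tau sz)(z,z)\,d\tau,\qquad K_{G,s}(z)=e^{\mathsf q(z)/2-B(G,s,z)}-1 .$$
For small $G$ and all $z$,
$$\tilde U(G+z)-\tilde U(G)-\tilde U'(G)\cdot z\ge c|z|^2.$$
For small $z$ this follows from positivity of the Hessian. For the remaining $z$ it follows from $\tilde U\ge c|\cdot|^2$, since $\tilde U(G)$ and $\tilde U'(G)$ are small. Thus $B\ge c|z|^2$.

It follows that every derivative of $1+K_{G,s}(z)$ in $(G,s,z)$ is bounded by a polynomial in $z$ times $e^{\mathsf q(z)/2-c|z|^2}$, uniformly for $(G,s)$ near zero. For small $\zeta$, the map $(G,s)\mapsto K_{G,s}\in\mathbf B$ is therefore smooth near zero. Also $K_{0,0}=0$.

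In the periodic partition function, rescale the field by $\sqrt\theta$ and use $\sum_xD\phi(x)=0$. The result is
$$e^{-N^d\tilde U(G)/\theta}\;\theta^{d(N^d-1)/2}\;Z^{\mathsf q}_N\;\mathbb E_N\prod_x\big(1+K_{G,\sqrt\theta}(D\phi(x))\big),$$
where the Gaussian normalisation satisfies $|\log Z_N^{\mathsf q}|\le CN^d$. The quoted theorem and Arzelà–Ascoli give
$$\tilde W(G,\theta)=\tilde U(G)-\tfrac d2\theta\log\theta+\theta\,\omega(G,\sqrt\theta),\tag{5.2}$$
with $\omega$ smooth near $(0,0)$.

**Stability.** By (5.2), $\tilde W(\cdot,\theta)$ is uniformly convex on a fixed ball around $0$ for all small $\theta$. Moreover, $\tilde W$ and $\tilde W_G$ tend to zero as $(G,\theta)\to0$. Use convexity when $G'$ is in that ball, and (5.1) when it is not. For small $(G,\theta)$ we obtain
$$\tilde W(G',\theta)-\tilde W(G,\theta)-\tilde W_G(G,\theta):(G'-G)\ge c|G'-G|^2\qquad\text{for all }G'.$$
Put $G'=G+\nabla\varphi$ and integrate. The null Lagrangian drops out, and (1.3) follows.

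**Local existence.** Concavity of $W$ in $\theta$ gives $\Psi_{\theta\theta}<0$. In case (E), the relation $\eta(\bar F,\bar\theta)=\bar\eta(0,r)$ thus determines $\bar\theta$ locally as a smooth function of $(r,\bar F)$. System (1.2) becomes a quasilinear wave system with elasticity tensor
$$\Psi_{FF}-\frac{\Psi_{F\theta}\otimes\Psi_{F\theta}}{\Psi_{\theta\theta}}\ \ge\ \Psi_{FF}.$$
In case (T) the tensor is $\Psi_{FF}$. Adding $a_0\mathsf n''$ makes either tensor positive definite and does not change the equation. The classical local existence theorem for such systems [HKM] gives a smooth solution, which stays in $\mathcal O$ for a positive time. ∎

## 6. Proof of Theorem 4

We suppress $\theta$ in $W$. Since $m=1$, Lemma 5 shows that $W$ is convex and $C^1$, with $p$-growth and $p$-coercivity.

Let $\mathcal X=W_0^{1,p}(O)$, or $W^{1,p}(\mathbb T^d)$ in the periodic case. Monotone operator theory [Li] gives a unique solution $h$ with
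$$h-h_b\in L^p(0,T;\mathcal X),\qquad \partial_th\in L^{p'}(0,T;\mathcal X^*).$$
This space embeds continuously in $C([0,T];L^2)$. Smooth functions $g$ with $g-h_b$ compactly supported in $[0,T]\times O$ are dense in it. Fix such a $g$.

**Energy estimate.** Put $g^N_x=Ng(t,x/N)$ and $\Phi_N=\frac12\mathbb E\operatorname{av}_x|y_x/N-g(t,x/N)|^2$. Itô's formula and summation by parts give
$$\Phi_N(t)-\Phi_N(0)=\int_0^t\Big(\theta|O|+o(1)-\mathbb E\operatorname{av}_x\big[(Dy-Dg^N)\cdot U'(Dy)+(y_x/N-g)\,\partial_tg\big]\Big)ds.\tag{6.1}$$
By assumption, $(Dy-Dg^N)\cdot U'(Dy)\ge c|Dy|^p-C$. Stopping and Gronwall's lemma therefore justify (6.1), exclude explosion, and give
$$\sup_{t\le T}\Phi_N+\int_0^TN^{-d}\,\mathbb EH\,dt\le C.\tag{6.2}$$
This bound suffices to construct the local limits $\mu_{t,r}$ of Section 3, now without velocities. It also allows us to pass to the limit in time integrals of observables of growth less than $p$.

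**Entropy at positive times.** Let $\pi$ be the reversible Gibbs law, taken modulo constants in the periodic case. Fix $\delta>0$. By (6.2), there is a time $s\le\delta/2$ with $\mathbb EH(s)\le C_\delta N^d$. Run the process from $s$ for one microscopic time unit, that is, for macroscopic time $N^{-2}$.

We have $\sum_x|\partial_x^2H|\le C(N^d+H)$. Itô's formula for $H$ and Gronwall's lemma give, in microscopic time $\tau$ and with sums over unfrozen sites,
$$\mathbb EH\big|_{\tau=1}+\mathbb E\int_0^1\sum_x|\partial_xH|^2\,d\tau\le C_\delta N^d .$$
By Girsanov's theorem, the path law has relative entropy at most $C_\delta N^d$ with respect to the driftless process. The endpoint of the driftless process has density at most $C^{N^d}$. The partition function of $\pi$ is also at most $C^{N^d}$.

Thus the density $\rho_t$ with respect to $\pi$ satisfies $\int\rho_t\log\rho_t\,d\pi\le C_\delta N^d$ at time $s+N^{-2}$, and hence at time $\delta$. The standard entropy dissipation inequality gives
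$$\int_\delta^T\sum_x\int\frac{|\partial_x\rho_t|^2}{\rho_t}\,d\pi\,dt\le C_\delta N^{d-2}.$$

**Local equilibrium.** For $\chi\in\mathcal C$ and an unfrozen site $x$, integration by parts and Cauchy–Schwarz give
$$\big|\mathbb E[\chi\,\partial_xH-\theta\,\partial_x\chi]\big|\le\theta\|\chi\|_\infty\Big(\int\frac{|\partial_x\rho_t|^2}{\rho_t}\,d\pi\Big)^{1/2}.$$
Average over translates and over time, and let $N\to\infty$. Since $\delta$ is arbitrary, $\mu_{t,r}$ satisfies (2.8) for almost every $(t,r)\in(0,T)\times O$.

Because $\partial_x\Pi_L=O(L^{-d})$, testing with $\chi\Pi_L$ shows that almost every ergodic component satisfies (2.8) as well. Theorem 1 and convexity of $W$ now give
$$\mu_{t,r}\big[(Dy-\nabla g)\cdot U'(Dy)\big]=\theta+\mu_{t,r}\big[(F-\nabla g)\cdot W_F(F)\big]\ge\theta+\big(\mu_{t,r}(F)-\nabla g\big)\cdot W_F(\nabla g).\tag{6.3}$$
For $r\notin\bar O$ the left side is zero, since the configuration there is frozen.

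**Conclusion.** Let $\hat h$ be a weak limit of $\mathbb Eh^N$ in $L^2((0,T)\times\mathbb T^d)$. Summation by parts gives $\nabla\hat h=\mu_{t,r}(F)$, which belongs to $L^p$. Since $\hat h=h_b$ off $O$ and $O$ is Lipschitz, $\hat h-h_b\in L^p(0,T;\mathcal X)$.

Pass to the limit in (6.1). Use Fatou's lemma for $Dy\cdot U'(Dy)$, which is bounded below, and then (6.3). The terms containing $\theta$ cancel, and we obtain
$$\limsup_N\tfrac12\mathbb E\|h^N(t)-g(t)\|_2^2\le\tfrac12\|h_0-g(0)\|_2^2-\int_0^t\!\!\int_O\big[(\hat h-g)\,\partial_tg+\nabla(\hat h-g)\cdot W_F(\nabla g)\big].$$
The subsequence and $\hat h$ do not depend on $g$. Let $g\to h$ in the solution space. The right side tends to zero, by the weak equation for $h$ tested with $\hat h-h$. Hence $\mathbb E\|h^N(t)-h(t)\|_2^2\to0$ along the subsequence. Every subsequence has such a further subsequence, so the theorem follows. ∎
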